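\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\Xcal{\mathcal{X}}
\def\Conv{\operatorname{Conv}}
\def\Tr{\operatorname{Tr}}

\begin{document}

\title{Locked Patches and Flip Graphs of Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Triangulations of the $n$-dimensional cube are known to be connected by
bistellar flips when $n\leq 4$. We prove that they are not connected by flips
when $n\geq 8$, and that the number of components is at least
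$2^{(3/8-o(1))2^n}$. The same statements hold for the toric Hilbert scheme of
the Segre variety $(\PP^1)^n$. Our triangulations are built from
\emph{patches}, which are oriented complexes subject to local axioms. In
dimension eight, the patch is given by an explicit formula on the complement of
the Hamming code.
\end{abstract}

\maketitle

\section{Introduction}

Bistellar flips are the elementary moves between triangulations of a polytope,
see~\cite{DRS} or~\cite{SantosICM} for surveys. Gelfand, Kapranov, and
Zelevinsky~\cite{GKZ} showed that any two \emph{regular} triangulations are
related by a sequence of flips. Santos~\cite{SantosDisc,SantosHilb} discovered
that the \emph{flip graph} of all triangulations can nevertheless be
disconnected, and used this to produce disconnected \emph{toric Hilbert
schemes}~\cite{PS,MT}.

The configurations of Santos were designed for this purpose, and the question
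remained for the classical families of polytopes, notably for products of two
simplices and for cubes. Liu~\cite{Liu} answered it for the first family by
showing that the flip graph of $\Delta^4\times\Delta^N$ is disconnected for
large $N$. As for cubes, De Loera~\cite{DeLoera} found that non-regular
triangulations first occur in dimension four. The regular triangulations of the
$4$-cube were enumerated in~\cite{HSYY}, and Pournin~\cite{Pournin} proved,
with the help of a computer, that its whole flip graph is connected. To our
knowledge, the question has not been decided for any cube of higher dimension.

We show that the flip graph of the $n$-cube is disconnected for all $n\geq8$.
The cases $n=5,6,7$ remain open.

Our construction shares a feature with the \emph{trianguloids} of Galashin,
Nenashev, and Postnikov~\cite{GNP}: a triangulation can be specified by labels
that obey local axioms, with no height function and no global compatibility
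test. We place acyclic orientations (equivalently, two-colored trianguloids) on the simplices of a low-dimensional
complex in the boundary of a cube, and call the result a \emph{patch}. Every
patch extends to a unimodular triangulation of the cube of one higher
dimension. One more local axiom guarantees that certain diagonals of this
triangulation survive every sequence of flips. Two-colored trianguloids on a
complex amount to the locally acyclic orientations of Santos, and the strategy
of freezing a part of the boundary is also his~\cite{SantosHilb}. What is new
here is a frozen structure that fits in a cube and extends without additional
vertices.

\subsection*{Outline}
Section~\ref{sec:prelim} contains background on flips. In
Section~\ref{sec:main8}, we define patches and describe the example in
dimension eight. Section~\ref{sec:motivation} compares patches with earlier
constructions, and Section~\ref{sec:main} gives the results for arbitrary $n$
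(Theorems~\ref{thm:all} and~\ref{thm:many}).

The proofs occupy the last three sections. We study the effect of a flip in
Section~\ref{sec:triang_to_orient}, extend patches to triangulations in
Section~\ref{sec:patch_to_triang}, and verify the axioms for our examples in
Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

A \emph{triangulation} of a polytope $P$ is a geometric simplicial complex
whose union is $P$ and whose vertices are vertices of $P$. We often identify a
simplex with its vertex set. A triangulation of $P$ restricts to a
triangulation of each face of $P$. It is called \emph{regular} if it is the
projection of the lower hull of a lifting of the vertices of $P$. A lattice
simplex is \emph{unimodular} if its vertices affinely generate all lattice
points of its affine span, and a complex is unimodular if all of its simplices
are.

A \emph{circuit} is a minimal affinely dependent set $Z$ of vertices of $P$.
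The signs in its affine dependence give a partition $Z=Z^+\sqcup Z^-$, and the
relative interiors of $\Conv(Z^+)$ and $\Conv(Z^-)$ intersect. Let
\[T_+(Z):=\{Y\subset Z\mid Z^+\not\subset Y\},\qquad
  T_-(Z):=\{Y\subset Z\mid Z^-\not\subset Y\}.\]

\begin{definition}\label{dfn:flip}
Suppose that a triangulation $\tau$ contains $T_+(Z)$ and that all maximal
simplices of $T_+(Z)$ have the same link $\Lambda$ in $\tau$. Replacing the
join $T_+(Z)*\Lambda$ with $T_-(Z)*\Lambda$ is called a \emph{flip}. The
\emph{flip graph} of $P$ has the triangulations of $P$ as vertices and the
flips as edges.
\end{definition}

Denote $C^n:=[0,1]^n$. A \emph{square} is a two-dimensional face of a cube.
Throughout, we put $d:=n-1$ and write $C^n=C^d\times[0,1]$. If $xy$ is an edge
of $C^d$ then $xy\times[0,1]$ is a square of $C^n$, so a triangulation $\tau$
of $C^n$ contains exactly one of its two diagonals. Hence
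\begin{equation}\label{eq:O_tau}
O_\tau:=\{x\to y\mid \text{$xy$ is an edge of $C^d$ and }
\{(x,0),(y,1)\}\in\tau\}
\end{equation}
is an orientation of the graph of $C^d$.

\begin{lemma}\label{lemma:square}
No square of $C^d$ is a directed cycle in $O_\tau$.
\end{lemma}

This is a statement about the $3$-cube that is familiar in mesh generation,
see~\cite{DLVC}. We include a proof in Section~\ref{sec:triang_to_orient}.

Consider a polynomial ring over a field with one variable of degree
$(v,1)\in\Z^{n+1}$ for each $v\in\{0,1\}^n$. The \emph{toric Hilbert scheme}
$H_n$ parametrizes the homogeneous ideals that have the same multigraded
Hilbert function as the ideal of the Segre embedding of $(\PP^1)^n$. We will
use the following consequence of the work of Maclagan and Thomas~\cite{MT}.

\begin{lemma}[{\cite[Section~1.4]{SantosHilb}}]\label{lemma:MT}
The number of connected components of $H_n$ is at least the number of
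components of the flip graph of $C^n$ that contain a unimodular triangulation.
\end{lemma}

\section{Main results: the case $n=8$}\label{sec:main8}

We first state the axioms, which make sense for any $d$. Given
$S\subset\{0,1\}^d$, let $\Xcal(S)$ be the set of faces of $C^d$ all of whose
vertices belong to $S$.

\begin{definition}\label{dfn:patch}
A \emph{patch} $\pi$ in $C^d$ consists of a set $S\subset\{0,1\}^d$, a
geometric simplicial complex $K$ with vertex set $S$, and an orientation of the
edges of $K$, subject to two axioms:
\begin{enumerate}
\item[(P1)] every simplex of $K$ lies in a face from $\Xcal(S)$, and $K$
restricts to a unimodular triangulation of each face from $\Xcal(S)$;
\item[(P2)] no triangle of $K$ is a directed cycle.
\end{enumerate}
We write $O_\pi$ for the set of directed edges of $K$ that are edges of $C^d$.
\end{definition}

The axioms say nothing about the faces outside $\Xcal(S)$, and they allow long
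directed cycles. Still, they are all that is needed.

\begin{theorem}\label{thm:extend}
For every patch $\pi$ in $C^d$, there is a unimodular triangulation $\tau$ of
$C^{d+1}$ such that $O_\pi\subset O_\tau$.
\end{theorem}

The next axiom says that reversing any single edge creates a directed square,
which Lemma~\ref{lemma:square} forbids.

\begin{definition}\label{dfn:locked}
A non-empty set $L$ of directed edges of $C^d$ is \emph{locked} if it satisfies
the following axiom:
\begin{enumerate}
\item[(P3)] for every edge $x\to y$ of $L$, there is a square of $C^d$ with
consecutive vertices $x,x',y',y$ such that $x\to x'$, $x'\to y'$, and
$y'\to y$ all belong to $L$.
\end{enumerate}
A patch $\pi$ is \emph{locked} if $O_\pi$ is locked.
\end{definition}

\begin{proposition}\label{prop:locked}
Let $\tau$ be a triangulation of $C^{d+1}$ and let $L\subset O_\tau$ be locked.
Then every triangulation $\tau'$ in the same component of the flip graph
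satisfies $L\subset O_{\tau'}$ and is non-regular.
\end{proposition}

We now describe a locked patch in $C^7$. Let $R\subset\F_8$ be the set of the
three roots of $z^3+z+1$. For any $\rho\in R$, we have
$R=\{\rho,\rho^2,\rho^4\}$ and $R^{-1}=\{\rho^6,\rho^5,\rho^3\}$, so
\begin{equation}\label{eq:partition}
\F_8^\times=\{1\}\sqcup R\sqcup R^{-1}.
\end{equation}
Index the seven coordinates by the elements of $\F_8^\times$. Define the
\emph{syndrome} of a vertex $x\in\{0,1\}^7$ and the set $S$ by
\begin{equation}\label{eq:S}
s(x):=\sum_{a\in\F_8^\times}x_a\,a\in\F_8,\qquad
S:=\{x\in\{0,1\}^7\mid s(x)\neq0\}.
\end{equation}
Thus $S$ consists of the $112$ vertices outside the Hamming code.
By~\eqref{eq:partition}, the rule
\begin{equation}\label{eq:rule}
x\to y\quad\Longleftrightarrow\quad s(y)/s(x)\in R
\end{equation}
assigns exactly one direction to each pair $x,y\in S$ with $s(x)\neq s(y)$. (It
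is the pullback of the Paley tournament on seven vertices.) In particular, it
orients the $336$ edges of $C^7$ that have both endpoints in $S$. Let $L_0$ be
the resulting set of directed edges.

\begin{proposition}\label{prop:hamming}
There is a locked patch $\pi$ in $C^7$ with $O_\pi=L_0$.
\end{proposition}

Together, these statements give our first main result.

\begin{theorem}\label{thm:eight}
The flip graph of $C^8$ is disconnected. More precisely, $C^8$ has a unimodular
triangulation that cannot be transformed into a regular one by flips.
\end{theorem}

A smaller cube cannot be handled in the same way.

\begin{proposition}\label{prop:sharp}
If $d\leq6$ and $\tau$ is a triangulation of $C^{d+1}$ then $O_\tau$ has no
locked subset.
\end{proposition}

\section{Related constructions}\label{sec:motivation}

This section compares the axioms with earlier constructions. Apart from
Lemma~\ref{lemma:prism}, nothing in it is needed for the proofs.

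\subsection{Trianguloids with two colors}
By~\cite[Theorem~3.6]{GNP}, triangulations of $\Delta^{m-1}\times\Delta^{k-1}$
correspond bijectively to trianguloids. A trianguloid assigns a subset of $k$
colors to each arrow from a lattice point $b$ of $(k-1)\Delta^{m-1}$ to a
lattice point $b+e_j$ of $k\Delta^{m-1}$, subject to four local axioms.

Let $k=2$ and call the colors $0$ and $1$. The first three axioms then say that
the arrow into $2e_i$ carries both colors, and that for $i\neq j$ the two
arrows into $e_i+e_j$ carry one color each, these colors being different. Write
$i\to j$ when the arrow from $e_i$ to $e_i+e_j$ has color $1$. The fourth
axiom, called the Hexagon axiom, becomes the condition that $i\to j\to l$
implies $i\to l$. This is Axiom~(P2). The two-color case of the theorem is
therefore the following classical description of triangulations of a prism,
which can also be found in~\cite[Section~1.2]{SantosHilb}.

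\begin{lemma}\label{lemma:prism}
Let $\sigma$ be a simplex whose edges are oriented without directed triangles.
Then exactly one triangulation of $\sigma\times[0,1]$ contains
$\{(u,0),(v,1)\}$ for all edges $u\to v$. Its maximal simplices are
\begin{equation}\label{eq:prism}
\{(u,0)\mid u\to v\}\cup\{(v,0),(v,1)\}\cup\{(w,1)\mid v\to w\},
\qquad v\in\sigma.
\end{equation}
\end{lemma}

Thus a patch is a family of two-colored trianguloids, one for each simplex of
$K$, that agree on common faces. Lemma~\ref{lemma:square} is the counterpart of
the Hexagon axiom for a square.

\subsection{Frozen subcomplexes}
Santos~\cite{SantosHilb} orients the edges of the $24$-cell so that no
triangular face is a directed cycle, while the reversal of any one edge creates
such a face. He then extends this orientation over a triangulation that uses
the center of the $24$-cell, and multiplies by a segment. The resulting
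diagonals are frozen because the triangles are faces of the polytope.

A cube has no triangular faces, so Axiom~(P3) uses squares. The interior point
is replaced by the vertices outside $S$. These vertices should meet every face
of large dimension, so that (P1) and (P2) can be checked on small faces. They
should also be sparse, so that $\Xcal(S)$ has enough squares for (P3). The
Hamming code has both properties: it meets every $4$-face of $C^7$, and its
complement spans exactly as many squares as edges.

\section{Main results: the case of arbitrary $n$}\label{sec:main}

Let $c_n$ be the number of components of the flip graph of $C^n$ that contain a
unimodular triangulation.

\begin{theorem}\label{thm:all}
For all $n\geq8$, we have $c_n\geq3$. In particular, the flip graph of $C^n$ is
disconnected.
\end{theorem}

When $\Xcal(S)$ is at most two-dimensional, the local condition of
Lemma~\ref{lemma:square} characterizes the orientations that come from
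triangulations.

\begin{proposition}\label{prop:local}
Suppose that $S\subset\{0,1\}^d$ and that $\Xcal(S)$ contains no $3$-face. For
an orientation $O$ of the edges in $\Xcal(S)$, the following are equivalent:
\begin{enumerate}
\item $O\subset O_\tau$ for some unimodular triangulation $\tau$ of $C^{d+1}$;
\item $O\subset O_\tau$ for some triangulation $\tau$ of $C^{d+1}$;
\item no square in $\Xcal(S)$ is a directed cycle in $O$.
\end{enumerate}
\end{proposition}

This leaves enough freedom to produce doubly exponentially many components.

\begin{theorem}\label{thm:many}
As $n\to\infty$, we have $c_n\geq 2^{(3/8-o(1))2^n}$.
\end{theorem}

Lemma~\ref{lemma:MT} transfers both theorems to the toric Hilbert scheme.

\begin{corollary}
The toric Hilbert scheme $H_n$ of $(\PP^1)^n$ is disconnected for all $n\geq8$,
and it has at least $2^{(3/8-o(1))2^n}$ connected components.
\end{corollary}

Our argument also applies to polytopes that have a cube as a face.

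\begin{corollary}\label{cor:faces}
If a polytope $P$ has a face affinely isomorphic to $C^8$ then the flip graph
of $P$ is disconnected. This applies to every product of at least eight
polytopes of positive dimension, and, for $N\geq16$, to the permutohedron of
the symmetric group $S_N$ and to the Birkhoff polytope of $N\times N$ matrices.
\end{corollary}

\section{From triangulations to orientations}\label{sec:triang_to_orient}

In this section, we prove Lemma~\ref{lemma:square} and
Propositions~\ref{prop:locked} and~\ref{prop:sharp}.

\begin{proof}[Proof of Lemma~\ref{lemma:square}]
Suppose that a square $F$ is a directed cycle
$u_0\to u_1\to u_2\to u_3\to u_0$. Put $a_i:=(u_i,0)$ and $b_i:=(u_i,1)$, with
indices modulo $4$, and restrict $\tau$ to the $3$-face $F\times[0,1]$.
By~\eqref{eq:O_tau}, each $a_ib_{i+1}$ is an edge of $\tau$, so no $a_{i+1}b_i$
is an edge of $\tau$.

After a cyclic shift of the indices, we may assume that $F\times\{0\}$ is cut
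along $a_0a_2$. The triangle $a_0a_1a_2$ lies in a tetrahedron whose fourth
vertex is some $b_j$. Since $a_0b_3$, $a_1b_0$, and $a_2b_1$ are not edges, we
get $j=2$. For the same reason, the triangle $a_2a_3a_0$ is joined to $b_0$.
Thus $a_0b_2$ and $a_2b_0$ are both edges of $\tau$. They cross at the center
of $F\times[0,1]$, a contradiction.
\end{proof}

The next lemma is a special case of an observation
from~\cite[Section~1.3]{SantosHilb}.

\begin{lemma}\label{lemma:one}
A flip in a triangulation of a polytope $P$ changes the diagonal of at most one
quadrilateral $2$-face of $P$.
\end{lemma}
\begin{proof}
Let $Z$ be the circuit of the flip, and suppose that the diagonal of a
quadrilateral face $F$ changes. By Definition~\ref{dfn:flip}, every simplex
that disappears contains $Z^-$, so $Z^-\subset F$. Then the face $F$ meets the
relative interior of $\Conv(Z^+)$, which forces $Z^+\subset F$. The only
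circuit inside $F$ is its whole vertex set. Therefore $F=\Conv(Z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:locked}]
For the first claim, we may assume by induction that $\tau'$ differs from
$\tau$ by a single flip. By Lemma~\ref{lemma:one}, $O_{\tau'}$ differs from
$O_\tau$ on at most one edge. Suppose that it differs on an edge $x\to y$ of
$L$, and let $x',y'$ be as in Axiom~(P3). Then $O_{\tau'}$ contains the
directed square $x\to x'\to y'\to y\to x$, contrary to
Lemma~\ref{lemma:square}. Hence $L\subset O_{\tau'}$.

Now suppose that $\tau'$ is regular, with height function $h$, and let
$g(x):=h(x,1)-h(x,0)$. An edge $x\to y$ of $O_{\tau'}$ satisfies
$h(x,0)+h(y,1)<h(x,1)+h(y,0)$, that is, $g(x)-g(y)>0$. Choose $x\to y$ in $L$
for which this difference is smallest. By (P3), it is the sum of the
differences along three other edges of $L$, which is impossible.
\end{proof}

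\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $L\subset O_\tau$ be locked. For each $e\in L$, fix a path of length three
as in (P3), and call it the \emph{detour} of $e$. Sending $e$ to the first edge
of its detour defines a map from the set of edges of $L$ leaving a given vertex
to itself. This map has no fixed points. It has no $2$-cycles either, since two
adjacent edges lie in a unique square, and at most one edge of a square can
have the other three as its detour. So the number of edges of $L$ leaving a
vertex is either zero or at least three, and if it equals three then each of
them is the first edge of a detour. The same holds for entering edges and last
edges of detours.

Call a vertex \emph{inner} if some edge of $L$ enters it and some edge of $L$
leaves it. The two middle vertices of a detour are inner. An inner vertex has
degree at least six, so $d=6$, and every inner vertex has exactly three
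entering and three leaving edges, all in $L$. By the previous paragraph, each
neighbor of an inner vertex is a middle vertex of a detour. Thus all $64$
vertices of $C^6$ are inner, and each of them is a source in exactly three
squares. But $C^6$ has $240>64\cdot3$ squares. Some square therefore has no
source and is a directed cycle, contrary to Lemma~\ref{lemma:square}.
\end{proof}

\section{From patches to triangulations}\label{sec:patch_to_triang}

We begin with a relative version of the standard \emph{pulling} construction,
cf.~\cite{Stanley,DRS}. As for cubes, if $U$ is a set of vertices of a polytope
$P$ then $\Xcal(U)$ denotes the set of faces of $P$ with all vertices in $U$.

\begin{lemma}\label{lemma:pull}
Suppose that each $F\in\Xcal(U)$ is given a triangulation $\tau_F$, in such a
way that $\tau_F$ restricts to $\tau_G$ on every face $G$ of $F$. Then some
triangulation $\tau$ of $P$ restricts to $\tau_F$ for all $F\in\Xcal(U)$. If
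$P=C^n$ and all $\tau_F$ are unimodular then $\tau$ can be chosen unimodular.
\end{lemma}
\begin{proof}
Fix a linear order on the vertices outside $U$. For a non-empty face
$F\notin\Xcal(U)$, let $v(F)$ be the first vertex of $F$ outside $U$. We define
$\tau_F$ for such faces by induction on the dimension, keeping the property
that $\tau_F$ restricts to $\tau_G$ on each face $G$ of $F$. There is nothing
to do when $F$ is a vertex.

Let $\dim F\geq1$ and $v:=v(F)$. By induction, the triangulations $\tau_G$ of
the faces $G$ of $F$ that avoid $v$ form a simplicial complex. Let $\tau_F$ be
the cone over this complex with apex $v$. The pyramids with apex $v$ over the
facets of $F$ that avoid $v$ form a subdivision of $F$, so $\tau_F$ is a
triangulation of $F$.

Let $G$ be a proper face of $F$. If $v\notin G$ then $\tau_F$ restricts to
$\tau_G$ by construction. If $v\in G$ then $G\notin\Xcal(U)$ and $v(G)=v$. The
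restriction of $\tau_F$ to $G$ is then the cone with apex $v$ over the
triangulations of the faces of $G$ that avoid $v$, and this is again $\tau_G$.
This completes the induction, and we put $\tau:=\tau_P$.

If $P=C^n$ then $v$ is at lattice distance one from every facet of $F$ that
avoids it. Hence each step preserves unimodularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extend}]
By Axiom~(P2), Lemma~\ref{lemma:prism} gives a triangulation of
$\sigma\times[0,1]$ for each $\sigma\in K$. Two of these prisms meet in the
prism over a common face, and their triangulations agree there by the
uniqueness in Lemma~\ref{lemma:prism}. So together they form a simplicial
complex $\widehat K$. A simplex of the form~\eqref{eq:prism} contains a
vertical edge of length one and projects onto the unimodular simplex $\sigma$.
Thus $\widehat K$ is unimodular.

Let $U:=S\times\{0,1\}$. The elements of $\Xcal(U)$ are the faces
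$F\times\{0\}$, $F\times\{1\}$, and $F\times[0,1]$ with $F\in\Xcal(S)$. By
Axiom~(P1), $\widehat K$ restricts to a triangulation of each of them.
Lemma~\ref{lemma:pull} now extends $\widehat K$ to a unimodular triangulation
$\tau$ of $C^{d+1}$. For every edge $x\to y$ of $O_\pi$, we have
$\{(x,0),(y,1)\}\in\widehat K$, so $O_\pi\subset O_\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Clearly (1) implies (2), and (2) implies (3) by Lemma~\ref{lemma:square}.
Assume (3). For each square in $\Xcal(S)$, choose a linear order on its
vertices that is consistent with $O$, cut the square along either diagonal, and
orient the diagonal according to this order. Different squares receive
different diagonals, so we obtain a patch $\pi$ with $O_\pi=O$. Now (1) follows
from Theorem~\ref{thm:extend}.
\end{proof}

\section{Proof of Theorems~\ref{thm:eight}, \ref{thm:all},
and~\ref{thm:many}}\label{sec:proofs}

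We start with the set $S\subset\{0,1\}^7$ defined in~\eqref{eq:S}. Let us call
the $3$-faces in $\Xcal(S)$ \emph{blocks}.

\begin{lemma}\label{lemma:blocks}
\leavevmode
\begin{enumerate}
\item Every face in $\Xcal(S)$ has dimension at most three, and every square in
$\Xcal(S)$ lies in exactly one block.
\item Every block has two opposite vertices $p,p'$ such that $s(p)=s(p')$ and
$s(p)/s(x)\in R$ for each of its six other vertices $x$. Two distinct vertices
of a block have equal syndromes only if they are opposite.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a face of $C^7$ with a vertex $x$ and with set of edge directions
$I\subset\F_8^\times$. The syndromes of its vertices form the coset $s(x)+W$,
where $W$ is the $\F_2$-span of $I$. The face belongs to $\Xcal(S)$ exactly
when $s(x)\notin W$. In that case $\dim W\leq2$, so $|I|\leq3$. If $I=\{a,b\}$
then $\dim W=2$, and $a+b$ is the only direction that can be added without
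enlarging $W$. This proves (1).

The directions of a block are $a$, $b$, $a+b$, and their only linear relation
is that their sum vanishes. Hence each of the four elements of $s(x)+W$ is the
syndrome of exactly one pair of opposite vertices. The trace
\[\Tr(z)=z+z^2+z^4=z(z^3+z+1)\]
has kernel $\{0\}\cup R$, and every two-dimensional subspace of $\F_8$ has the
form $W=\{t\mid \Tr(t/\mu)=0\}$ for some $\mu\in\F_8^\times$.
By~\eqref{eq:partition}, we get
\[s(x)+W=\F_8\setminus W=\{\mu\}\cup\mu R^{-1}.\]
The two vertices with syndrome $\mu$ therefore satisfy (2).
\end{proof}

We call $p$ and $p'$ the \emph{poles} of the block.

\begin{proof}[Proof of Proposition~\ref{prop:hamming}]
Cut each block into the six tetrahedra spanned by the six shortest edge paths
between its poles. This is the standard unimodular triangulation of a $3$-cube.
Let $K$ consist of these tetrahedra and their faces, together with all vertices
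and edges in $\Xcal(S)$. By Lemma~\ref{lemma:blocks}(1), two blocks share at
most an edge and every square in $\Xcal(S)$ lies in a block. Thus $K$ is a
simplicial complex that satisfies Axiom~(P1).

By Lemma~\ref{lemma:blocks}(2), the only edges of $K$ whose endpoints have
equal syndromes are those that join the two poles of a block. Orient these
edges arbitrarily, and orient all other edges of $K$ by~\eqref{eq:rule}.

Each tetrahedron of a block consists of its two poles and two other vertices.
So each triangle of $K$ in this block contains both a pole and a non-pole. If
it were a directed cycle, it would have an edge from a pole to a non-pole. By
Lemma~\ref{lemma:blocks}(2), there is no such edge. This proves Axiom~(P2).

It remains to check Axiom~(P3). Let $x\to y$ be an edge of $L_0$, and write
$s(x)=t$ and $s(y)=\rho t$ with $\rho\in R$. This edge has direction
$a=(1+\rho)t$. The element $b:=(1+\rho^4)t$ is nonzero and different from $a$.
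Let $x'$ and $y'$ be obtained from $x$ and $y$ by changing the coordinate
indexed by $b$, so that $x,x',y',y$ are consecutive vertices of a square. From
$\rho^3=\rho+1$, we get $\rho^4=\rho^2+\rho$ and $\rho^6=\rho^2+1$. Therefore
\[s(x')=t+b=\rho^4t,\qquad s(y')=\rho t+b=(1+\rho^2)t=\rho^6t.\]
In particular, $x',y'\in S$. Since $\rho^7=1$, we find
\[\frac{s(x')}{s(x)}=\rho^4,\qquad \frac{s(y')}{s(x')}=\rho^2,\qquad
\frac{s(y)}{s(y')}=\rho^2.\]
All three ratios belong to $R$, so the path $x\to x'\to y'\to y$ lies in $L_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:eight} and~\ref{thm:all}]
Let $n\geq8$ and regard $C^7$ as a face of $C^{n-1}$. The patch $\pi$ of
Proposition~\ref{prop:hamming} is then a locked patch in $C^{n-1}$. Reversing
all of its edges gives another locked patch $\pi'$. By
Theorem~\ref{thm:extend}, there are unimodular triangulations $\tau$ and
$\tau'$ of $C^n$ with $O_\pi\subset O_\tau$ and $O_{\pi'}\subset O_{\tau'}$. By
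Proposition~\ref{prop:locked}, they lie in different components of the flip
graph, and neither component contains a regular triangulation. The standard
triangulation of $C^n$ by the hyperplanes $x_i=x_j$ is regular and unimodular,
so it lies in a third component.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faces}]
Identify the given face with $C^8$, and let $\tau,\tau'$ be its triangulations
from the previous proof. Both extend to $P$, by Lemma~\ref{lemma:pull} with $U$
the vertex set of this face. Since Lemma~\ref{lemma:one} holds for flips in
$P$, the proof of Proposition~\ref{prop:locked} shows that these flips preserve
$L_0$. The two extensions thus lie in different components.

A product of at least eight polytopes of positive dimension has a product of
eight edges as a face. For the permutohedron, take the face of an ordered set
partition into eight pairs and $N-16$ singletons. For the Birkhoff polytope,
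take the block diagonal matrices with blocks of the same sizes.
\end{proof}

For Theorem~\ref{thm:many}, we choose the locked set at random. Random locked
structures were used by Liu~\cite{Liu} for zonotopal tilings. The sign pattern
that we start from is the usual one for anticommuting generators, which also
appears in~\cite{Huang}. We need the Lov\'asz Local Lemma in the following form
(see~\cite[Lemma~5.1.1]{AS}). Suppose that each of $M$ events is mutually
independent of all but at most $D$ of the others and has probability at most
$q(1-q)^D$, where $0\leq q<1$. Then none of the events occurs with probability
at least $(1-q)^M$.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $d=n-1$ be large. The \emph{weight} of a vertex of $C^d$ is the sum of its
coordinates. For each $j$ with $d/3\leq4j+1$ and $4j+3\leq2d/3$, take the
\emph{band} of all vertices of weight $4j+1$, $4j+2$, or $4j+3$. Let $S$ now be
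the union of these bands. The weight of a random vertex is concentrated near
$d/2$ and is asymptotically equidistributed modulo $4$, so
\[|S|=(3/4-o(1))2^d.\]
The vertices of a $3$-face have four consecutive weights, so $\Xcal(S)$
contains no $3$-face. In a band with middle weight $w$, an edge between weights
$w-1$ and $w$ lies in $d-w$ squares of $\Xcal(S)$, and an edge between weights
$w$ and $w+1$ lies in $w$ such squares. Both numbers are at least $d/3$.

Call an oriented square \emph{odd} if an odd number of its edges agree with a
cyclic direction around it. Orient an edge $\{x,x+e_i\}$ of $\Xcal(S)$ towards
$x+e_i$ if $x_1+\dots+x_{i-1}$ is even, and towards $x$ otherwise. In a square
with directions $i<j$, the two edges of direction $i$ point the same way and
the two edges of direction $j$ point opposite ways. So all squares are odd.

Choose a uniformly random subset $A\subset S$, and let $O_A$ be obtained by
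reversing the edges that have exactly one endpoint in $A$. An even number of
edges of each square is reversed, so all squares remain odd. In particular,
none of them is a directed cycle. By Proposition~\ref{prop:local}, each $O_A$
is contained in $O_\tau$ for some unimodular triangulation $\tau$ of $C^n$. By
Proposition~\ref{prop:locked}, distinct locked orientations $O_A$ give distinct
components of the flip graph. It remains to count these orientations.

For an edge $e$ of $\Xcal(S)$, let $B_e$ be the event that the condition in
(P3) fails for $e$ in $O_A$. Condition on which endpoints of $e$ lie in $A$,
and let $x\to y$ be the resulting direction of $e$. For a square $x,x',y',y$ in
$\Xcal(S)$, we have both $x\to x'$ and $y'\to y$ with probability $1/4$. In
that case $x'\to y'$ as well, because the square is odd. Different squares
through $e$ involve disjoint pairs $\{x',y'\}$, so
\[\Pr(B_e)\leq \varepsilon:=(3/4)^{d/3}.\]
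The event $B_e$ depends only on the membership in $A$ of the at most $2d$
vertices adjacent to an endpoint of $e$. Each vertex is adjacent to an endpoint
of at most $d^2$ edges. For large $d$, we may thus apply the Local Lemma with
$D=2d^3$, $q=2\varepsilon$, and $M\leq d2^d$. It shows that $O_A$ is locked
with probability at least
\[(1-2\varepsilon)^{d2^d}=2^{-o(2^d)}.\]

Finally, two subsets give the same orientation only if their symmetric
difference is a union of connected components of the graph of $\Xcal(S)$. Each
component has at least $d/3$ vertices, so there are $o(2^d)$ components. Hence
the number of distinct locked orientations $O_A$ is at least
\[2^{|S|-o(2^d)}=2^{(3/4-o(1))2^d}=2^{(3/8-o(1))2^n}.\qedhere\]
\end{proof}

\end{document}
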